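\documentclass[letterpaper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{theon}{Theorem}
\renewcommand{\thetheon}{\Alph{theon}}

\def\Br{{\rm Br}}
\def\NS{{\rm NS}}
\def\End{{\rm End}}
\def\Res{{\rm Res}}
\def\Ad{{\rm Ad}}
\def\Spec{{\rm Spec}}
\def\H{{\rm H}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\P{{\mathbb P}}
\def\T{{\mathbb T}}
\def\O{{\cal O}}
\def\cB{{\cal B}}
\def\cH{{\cal H}}
\def\cM{{\cal M}}
\def\cV{{\cal V}}
\def\g{{\mathfrak g}}
\def\n{{\mathfrak n}}
\def\cond{{\mathfrak c}}
\def\Ga{\Gamma}
\def\ov{\overline}

\title{Uniform boundedness of the Galois-invariant Brauer groups
of K3 surfaces in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
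\maketitle

\begin{abstract}
\noindent Let $k$ be a finitely generated field of characteristic $p>0$. We prove that the Galois-invariant geometric Brauer group of a K3 surface of finite height over $k$ is the direct sum of a divisible $p$-group and a finite group whose order is bounded in terms of $k$ alone. When the divisible part vanishes over all finite extensions, this gives the conjectures of V\'arilly-Alvarado and Shafarevich, with their $p$-primary parts. This is so, for instance, for all ordinary K3 surfaces whose Picard number is not $1$ modulo $3$.
\end{abstract}

\section*{Introduction}

Let $X$ be a K3 surface over a finitely generated field $k$. Choose an algebraic closure $\bar k$, and write $\Ga={\rm Aut}(\bar k/k)$ and $\ov X=X\times_k\bar k$. The image of $\Br(X)$ in $\Br(\ov X)$ is the transcendental Brauer group
\[ \Br(\ov X)^k\subset\Br(\ov X)^\Ga. \]
It is finite in characteristic $0$ \cite{SZ08}. In characteristic $p>0$ its prime-to-$p$ part is finite \cite{SZ15,Ito18}, and Lazda and Skorobogatov \cite{LS24} proved that its $p$-primary part is finite when $X$ has finite height; see also \cite{LQ24}. When $X$ is supersingular, $p$ kills all of $\Br(\ov X)$.

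One expects this finiteness to be uniform in $X$. For number fields of bounded degree, V\'arilly-Alvarado \cite{VA17} conjectured that $\Br(X)$ modulo constant classes has bounded order once the lattice $\NS(\ov X)$ is fixed, and Shafarevich \cite{Sha96} conjectured that only finitely many such lattices occur. In characteristic $p$ there is a new difficulty. The Frobenius twists of $X$ are also K3 surfaces over $k$, and together they detect almost all of $\Br(\ov X)^\Ga$. So this is the group that has to be bounded. But its $p$-primary part is governed by the slope $1$ part of crystalline cohomology, whose Galois invariants need not be algebraic. Indeed, D'Addezio \cite{DA24} found abelian surfaces for which the corresponding group contains $\Q_p/\Z_p$.

Our main result says that for K3 surfaces such divisible subgroups are the only obstacle. We say that $k$ has {\em degree at most $d$} if it is an extension of degree at most $d$ of a purely transcendental extension of $\F_p$.

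\begin{theon}\label{A}
For every prime $p$ and every $d\geq1$ there is a constant $N=N(p,d)$ with the following property. If $k$ is finitely generated of characteristic $p$ and degree at most $d$, and $X$ is a K3 surface of finite height over $k$, then
\[ \Br(\ov X)^\Ga\cong(\Q_p/\Z_p)^{\oplus r}\oplus F \]
for some $r\geq0$ and some finite group $F$ of order at most $N$.
\end{theon}

There is no hypothesis on $p$, on the polarisation, on the places of bad reduction, or on the separability of the map to moduli. Let us call $X$ {\em exceptional} if it has finite height and $\Br(\ov X)^{\Ga'}$ is infinite for some open subgroup $\Ga'\subset\Ga$.

\begin{theon}\label{B}
Fix $p$ and $d$, and consider K3 surfaces $X$ of finite height over finitely generated fields $k$ of characteristic $p$ and degree at most $d$.
\begin{enumerate}
\item[{\rm(1)}] If $X$ is not exceptional, then $|\Br(\ov X)^k|\leq N(p,d)$, and the lattice $\NS(\ov X)$ belongs to a finite set depending only on $p$ and $d$.
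\item[{\rm(2)}] If $X$ is exceptional, then over a suitable finite extension of $k$ the Frobenius twists of $X$ have transcendental Brauer groups of unbounded order.
\end{enumerate}
\end{theon}

The algebraic Brauer group of a K3 surface, modulo constants, has absolutely bounded order. Thus (1) gives both conjectures for non-exceptional surfaces, and (2) shows that the restriction is necessary. It is a mild restriction, as the next result shows.

\begin{theon}\label{C}
Let $X$ have finite height $h$ and geometric Picard number $\rho$.
\begin{enumerate}
\item[{\rm(1)}] If $X$ is ordinary and $\rho\not\equiv1\bmod3$, then $X$ is not exceptional.
\item[{\rm(2)}] Suppose that, for some $\ell\neq p$, the Zariski closure of the image of $\Ga$ in ${\rm GL}(\H^2(\ov X,\Q_\ell(1)))$ contains the special orthogonal group of $\NS(\ov X)^\perp$. Then $X$ is exceptional if and only if $\rho=21-2h$.
\end{enumerate}
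\end{theon}

The closest earlier results in characteristic $p$ are due to Ambrosi. He bounded the $\ell$-primary part of the Brauer group in one-dimensional families, for a fixed $\ell\neq p$ \cite{Amb17}, and its prime-to-$p$ part for the forms of a fixed variety \cite{Amb19}. These extend theorems of Cadoret--Charles \cite{CC20} and Orr--Skorobogatov \cite{OS18}. Over function fields of characteristic $0$, uniform bounds for torsion points of abelian varieties were recently obtained by Looper--Yap \cite{LY26} and then Gao--Gu \cite{GG26}.

As in \cite{OSZ21}, we reduce to a question about endomorphism rings of abelian varieties. There are then two main steps. The first is that every semistable abelian variety over a global function field satisfies Szpiro's inequality after a {\em purely inseparable} isogeny (Theorem \ref{szpiro}). Such an isogeny does not change the \'etale $p$-adic Tate module, and this is what gives access to $\Br(\ov X)^\Ga\{p\}$. The use of Harder--Narasimhan filtrations to construct isogenies goes back to R\"ossler \cite{Ros20} and Yuan \cite{Yua21}. The second step is an open image theorem over a base of any dimension, for points satisfying Szpiro's inequality (Theorem \ref{open}). It combines the limit subgroups and fixed point estimates of Cadoret--Tamagawa \cite{CT12} with the observation, due to Hindry--Silverman \cite{HS88} and also used in \cite{LY26}, that Szpiro's inequality forces many bad places to have small multiplicity. This step needs only one auxiliary prime $\ell\neq p$. It argues by contradiction, and so leaves the following open.

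\medskip
\noindent{\bf Question.} Can $N(p,d)$ be made explicit?

\subsection*{Notation and conventions}

\begin{itemize}
\item All base fields have characteristic $p$. We write $K=\F_p(t)$ and $\F=\ov\F_p$. The letter $\ell$ denotes a prime other than $p$, while $\lambda$ is any prime, {\em possibly $p$}.
\item For an abelian variety $A/k$ we set $T_\lambda A=\lim_nA[\lambda^n](\bar k)$ and $V_\lambda A=T_\lambda A\otimes\Q$. Every $\Ga$-stable lattice in $V_\lambda A$ is the Tate module of an abelian variety related to $A$ by an isogeny of $\lambda$-power degree. (For $\lambda=p$, note that a finite $\Ga$-stable subgroup of $A(\bar k)$ is an \'etale subgroup scheme of some Frobenius twist of $A$.)
\item We freely use the theorem of Zarhin and Mori \cite[Ch.~XII]{MB85}: over a finitely generated field, $V_\ell A$ is semisimple with commutant $\End(A)\otimes\Q_\ell$.
\item An abelian scheme has {\em level $\ell^2$} if its $\ell^2$-torsion is constant. Its $\ell$-adic monodromy group is then a torsion-free pro-$\ell$ group with connected Zariski closure. In particular, it is semistable at all discrete valuations, and it acquires no new endomorphisms on finite covers of the base.
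\item Two abelian varieties over $k$ have {\em the same factors} if their simple isogeny factors over $\bar k$ agree, multiplicities being ignored.
\item In a sequence indexed by $i$, the word `bounded' and the symbol $O(\cdot)$ refer to constants independent of $i$.
\end{itemize}

\section{The geometric Brauer group}

Let $X$ be a K3 surface of finite height over a finitely generated field $k$. Set
\[ \Lambda_\lambda=\H^2_{\rm fppf}(\ov X,\Z_\lambda(1)),\qquad \NS_\lambda=\NS(\ov X)\otimes\Z_\lambda. \]
The cup-product makes $\Lambda_\lambda$ a unimodular $\Z_\lambda$-lattice. For $\lambda=p$ this holds because $\Lambda_p\otimes_{\Z_p}W(\bar k)$ is the slope $1$ part of crystalline cohomology, which is an orthogonal direct summand \cite[II.7.2]{Ill79}. In a family of constant height these lattices form a lisse $\Z_p$-sheaf, by the Newton--Hodge filtration \cite{Kat79}. The Kummer sequence gives an isomorphism of $\Ga$-modules
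\begin{equation}\label{br}
\Br(\ov X)\{\lambda\}\cong(\Lambda_\lambda/\NS_\lambda)\otimes\Q/\Z,
\end{equation}
in which $\Lambda_\lambda/\NS_\lambda$ is torsion-free; for $\lambda=p$ see \cite[\S1]{LS24}. The statement we shall actually prove is the following.

\begin{theo}\label{lattice}
There is an integer $c=c(p,d)\geq1$ with the following property. Let $k$ have degree at most $d$, let $X/k$ have finite height, and let $\Lambda=\Lambda_\lambda$ for a prime $\lambda$. Then there is an open subgroup $\Ga'\subset\Ga$ of index at most $c$ such that the sublattices $\Lambda^0=\Lambda^{\Ga'}$ and $\Lambda^1=(\Lambda^0)^\perp$ satisfy
\begin{enumerate}
\item[{\rm(a)}] $c\Lambda\subset\Lambda^0\oplus\Lambda^1$;
\item[{\rm(b)}] $c$ kills $(\Lambda^1\otimes\Q/\Z)^{\Ga'}$.
\end{enumerate}
\end{theo}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}, assuming Theorem \ref{lattice}]
Finite subgroups of ${\rm GL}_{22}(\Z)$ have bounded order. So, after increasing $c$, we can assume that $\Ga'$ acts trivially on $\NS(\ov X)$. By \eqref{br} there is an exact sequence
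\[ 0\to D\to\Br(\ov X)\{\lambda\}\to(\Lambda/\Lambda^0)\otimes\Q/\Z\to0,\qquad D=(\Lambda^0/\NS_\lambda)\otimes\Q/\Z. \]
By (a), multiplication by $c$ on $\Lambda/\Lambda^0$ factors through $\Lambda^1$. Hence (b) shows that $c^2\,\Br(\ov X)\{\lambda\}^{\Ga'}\subset D$. Taking the trace from $\Ga'$ to $\Ga$, we see that $c^2\cdot c!$ maps $\Br(\ov X)\{\lambda\}^\Ga$ into its maximal divisible subgroup. That subgroup is zero for $\lambda\neq p$ by \cite{SZ15,Ito18}. As $\Br(\ov X)$ embeds in $(\Q/\Z)^{\oplus21}$, Theorem \ref{A} holds with $N=(c^2\cdot c!)^{21}$.

If $X$ is not exceptional, then $r=0$, and $D=0$ for all $\lambda$. So $\NS_\lambda=\Lambda^0$, and its discriminant group $\Lambda/(\Lambda^0\oplus\Lambda^1)$ is killed by $c$. There are only finitely many lattices of bounded rank and discriminant, which proves Theorem \ref{B}(1).

If $X$ is exceptional, extend $k$ so that $r>0$. The transcendental Brauer group of the $n$th Frobenius twist of $X$ is $\Br(\ov X)^{k^{1/p^n}}$. The union of these groups is the transcendental Brauer group over the perfect closure of $k$. The quotient of $\Br(\ov X)^\Ga$ by this union has finite exponent \cite[Theorem 5.4.12]{CTS21}, so the union is infinite.
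\end{proof}

\begin{lem}\label{global}
It is enough to prove Theorem \ref{lattice} when $k$ is a separable extension of $K$ of degree at most $d$.
\end{lem}

\begin{proof}
The statement depends only on $\Lambda$ and the image of $\Ga$ in ${\rm O}(\Lambda)$. These do not change if we adjoin a variable to $k$, or replace $X$ by a Frobenius twist. So we can assume that $k$ is separable of degree at most $d$ over $K(t_1,\ldots,t_n)$. Spread $X$ out to a family of constant height over a finite \'etale cover of an open subset of ${\mathbb A}^n_K$. The image of $\Ga$ is a compact $\lambda$-adic Lie group, so its Frattini subgroup is open. By Hilbert's irreducibility theorem, the image is unchanged on specialising to the fibre over a suitable $K$-point \cite[\S10.6]{Ser89}.
\end{proof}

\section{Purely inseparable isogenies}

In this section $k$ is the function field of a smooth projective curve $C$ over a finite field. Let $A/k$ be a semistable abelian variety of dimension $g$, with set of bad places $S$. Write $\omega_A$ for the Hodge bundle of its N\'eron model, and put
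\[ h(A)=\deg\omega_A,\qquad \chi(A)=2\,{\rm genus}(C)+\deg S+1. \]
Then $\chi(A)$ is an isogeny invariant. We recall from \cite[Chs.~IX, XI, XII]{MB85} that $h(A)\geq0$, that $h(A^\vee)=h(A)$, that $(A\times A^\vee)^4$ has a principal polarisation (Zarhin's trick), and that an isogeny class has only finitely many members of bounded height.

The first de Rham cohomology of $A$ extends to a vector bundle $\cH_A$ on $C$, functorial in $A$ and containing $\omega_A$ as a subbundle. It has a connection $\nabla$ with logarithmic poles along $S$, and horizontal maps
\[ F\colon{\rm Fr}^*\cH_A\to\cH_A,\qquad V\colon\cH_A\to{\rm Fr}^*\cH_A, \]
where ${\rm Fr}$ is the absolute Frobenius of $C$; see \cite[\S4]{KT03} and \cite[Chs.~III, VI]{FC90}. We have $VF=0$ and $\ker F={\rm Fr}^*\omega_A$. Write $\mu_{\max}$ and $\mu_{\min}$ for the extreme Harder--Narasimhan slopes of a bundle, and put $\mu(A)=\mu_{\max}(\cH_A)$. For a bundle $E$ of rank at most $2g$, the bound of \cite{SB98} on the instability of Frobenius pullbacks gives
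\begin{equation}\label{sb}
\begin{split}
\mu_{\max}({\rm Fr}^*E)&\leq p\,\mu_{\max}(E)+2g\chi(A),\\
\mu_{\min}({\rm Fr}^*E)&\geq p\,\mu_{\min}(E)-2g\chi(A).
\end{split}
\end{equation}

\begin{lem}\label{descent}
Let $a_0\geq2g\chi(A)$, and suppose that $\mu(A)>(2p)^{2g}a_0$. Then there is a purely inseparable isogeny $\phi\colon A'\to A$ such that $h(A')<h(A)$, and such that every isogeny $A_0\to A$ with $\mu(A_0)\leq a_0$ factors through $\phi$.
\end{lem}

\begin{proof}
The bundle $\cH=\cH_A$ has at most $2g$ slopes. So for some $a=(2p)^ja_0$ with $0\leq j<2g$, none of them lies in $(a,2pa]$. Thus $\cH$ has a non-zero subbundle $P_0$ with $\mu_{\min}(P_0)>2pa$ and $\mu_{\max}(\cH/P_0)\leq a$. By \eqref{sb}, all slopes of $(\cH/P_0)\otimes\Omega^1_C(\log S)$ and of ${\rm Fr}^*(\cH/P_0)$ are at most $2pa$. Hence $P_0$ is stable under $\nabla$ and $V$.

Put $P_{i+1}=F({\rm Fr}^*P_i)$. These subsheaves are stable under $\nabla$ and killed by $V$. As long as they are non-zero, \eqref{sb} gives $\mu_{\min}(P_{i+1})\geq\mu_{\min}(P_i)+a$. So they are eventually zero. Let $P$ be the saturation of the last non-zero $P_i$. Then $P$ is stable under $\nabla$ and $V$, it is killed by $F$ and so lies in $\omega_A$, and $\mu_{\min}(P)>a_0$.

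Let $M$ be the Dieudonn\'e module of $A[p^\infty]$ over a Cohen ring of $k$, so that $M/p=\cH_k$. Define $M'\supset M$ by $pM'/pM=P_k$. It is stable under $\nabla$, $F$ and $V$. Over a field with a finite $p$-basis, the Dieudonn\'e functor is an anti-equivalence between $p$-divisible groups and Dieudonn\'e crystals \cite[Main Theorem 1]{dJ95}. So $M\subset M'$ comes from an isogeny $\phi\colon A'\to A$. Its kernel is killed by Frobenius, as $F$ kills $M'/M$. If $\pi\colon A_0\to A$ is an isogeny and $\mu(A_0)\leq a_0$, then $\pi^*P=0$ for reasons of slope. So $\pi^*$ maps $M'$ into the Dieudonn\'e module of $A_0$, and $\pi$ factors through $\phi$.

Finally, let $Q$ be the closure of $\ker\phi$ in the N\'eron model of $A'$. It is a finite flat group scheme of height one, so its co-Lie complex gives an exact sequence of vector bundles
\[ 0\to{\rm Fr}^*\omega_Q\to\omega_A\overset{\phi^*}{\longrightarrow}\omega_{A'}\to\omega_Q\to0. \]
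By construction the kernel of $\phi^*$ is $P$. Hence $h(A)-h(A')=(1-1/p)\deg P>0$.
\end{proof}

\begin{theo}\label{szpiro}
For every semistable abelian variety $A/k$ of dimension $g$ there is a purely inseparable isogeny $B\to A$ such that
\[ h(B)\leq2g^2(2p)^{4g}\chi(A). \]
It induces isomorphisms $T_\lambda B\cong T_\lambda A$ for all primes $\lambda$, including $p$.
\end{theo}

\begin{proof}
Choose an isogeny $A_0\to A$ with $h(A_0)$ minimal. By Lemma \ref{descent} we have $\mu(A_0)\leq a_0$, where $a_0=(2p)^{2g}\cdot2g\chi(A)$. Among the factorisations $A_0\to B\to A$ with $B\to A$ a purely inseparable isogeny, choose one in which $B\to A$ has the largest degree. A second application of Lemma \ref{descent} gives $\mu(B)\leq(2p)^{2g}a_0$. To conclude, note that $h(B)\leq g\mu(B)$.
\end{proof}

The next statement is known; for semisimplicity at $p$ see \cite[Theorem 1.1.2]{DA23}. Theorem \ref{szpiro} gives a quick proof.

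\begin{cor}\label{tate}
For every prime $\lambda$, the $\Ga$-module $V_\lambda A$ is semisimple, and the map $\End(A)\otimes\Q_\lambda\to\End_\Ga(V_\lambda A)$ is surjective.
\end{cor}

\begin{proof}
We repeat Tate's argument. Let $D$ be the image of this map, a semisimple algebra. Let $U\subset V_\lambda A$ be $\Ga$-stable, and put $T_n=(U\cap T_\lambda A)+\lambda^nT_\lambda A$. By Theorem \ref{szpiro}, $T_n$ is the image of $T_\lambda B_n$ under an isogeny $B_n\to A$ with $h(B_n)$ bounded. Infinitely many $B_n$ are isomorphic. So there are $m$, infinitely many $n$, and $u_n\in D$, such that $u_nT_m=T_n$. A limit point of the $u_n$ has image $U$. The right ideal of elements of $D$ with image in $U$ is generated by an idempotent, so $U$ is a direct summand. Applying this to graphs in $V_\lambda(A^2)$ shows that $\End_\Ga(V_\lambda A)$ lies in the bicommutant of $D$, which is $D$.
\end{proof}

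\section{Monodromy along rational curves}

Fix $\ell\neq p$. For an abelian scheme $A$ over a smooth connected $\F_p$-variety $Y$, or over its function field, let $\g(A)$ be the Lie algebra of the image of the geometric fundamental group in ${\rm GL}(V_\ell A)$. It is semisimple \cite[1.3.9, 3.4.12]{Del80}. As a Lie algebra with an action of $\pi_1(Y)$, it is the same for abelian varieties with the same factors.

For $A$ over $K$, let $\cond(A)$ be the degree of the Artin conductor of the Galois representation $\g(A)$. If $\g(A)\neq0$, then $\cond(A)\geq1$, because $\P^1_\F$ is simply connected.

An {\em inertia element} of $\pi_1(Y)$ is an element coming from the Galois group of $\F((s))$ through some morphism $\Spec\,\F((s))\to Y$. Call $A$ {\em untwisted} if every inertia element acting trivially on $\g(A)$ acts trivially on $V_\ell A$.

\begin{lem}\label{untwist}
After shrinking $Y$, there is an untwisted abelian scheme $A'$ over $Y$ with the same factors as $A$, and of dimension bounded in terms of $\dim A$ and $\ell$.
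\end{lem}

\begin{proof}
Let $\Pi^{\rm ar}$ be the image of $\pi_1(Y)$ in ${\rm GL}(T_\ell A)$. Let $\Pi'\subset\Pi^{\rm ar}$ be the kernel of reduction modulo $\ell^2$, and $Y'\to Y$ the corresponding cover. Put $A_1=\Res_{Y'/Y}(A_{Y'})$, so that $V_\ell A_1=V_\ell A\otimes\Q_\ell[\Pi^{\rm ar}/\Pi']$. Let $J\subset\Pi^{\rm ar}$ be the normal subgroup generated by the inertia elements acting trivially on $\g(A)$. It is finite, since $\g(A)$ has trivial centre. So it meets $\Pi'$ trivially and commutes with $\Pi'$. It follows that $(V_\ell A_1)^J$ is, as a $\Pi'$-module, a non-zero multiple of $V_\ell A$. It remains to show that $(V_\ell A_1)^J$ is the Tate module of an abelian subvariety $A'$.

Let $E$ be the centre of $\End(A_1)\otimes\Q$. The isotypic components of $V_\ell A_1\otimes\ov\Q_\ell$ correspond to the homomorphisms $E\to\ov\Q_\ell$, and the $J$-invariants are a sum of such components. If $\gamma$ is an inertia element and $e\in E$, then ${\rm tr}(e\gamma)\in\Q$. Indeed, $e$ and $\gamma$ act on the torus, the abelian variety and the lattice given by semistable reduction, as in \cite[IX.4]{SGA7}. So if $\gamma$ has finite order in $\Pi^{\rm ar}$ and is trivial on one component, it is trivial on all components belonging to the same simple factor of $E$. Hence $(V_\ell A_1)^J$ is cut out by an idempotent of $E$.
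\end{proof}

\begin{lem}\label{big}
Let $W$ be a normal projective variety of dimension $n$ over $\F$, with a very ample divisor $L$ and an effective Cartier divisor $D$. For every integer $b\geq1$ there is an $\epsilon>0$ with the following property. Let $\pi\colon W'\to W$ be finite and surjective with $W'$ normal and integral, and let $D'$ be an open and closed subscheme of $\pi^*D$ with $(\pi^*L)^{n-1}\cdot D'\leq\epsilon\deg\pi$. Then $\pi^*L-bD'$ is big.
\end{lem}

\begin{proof}
Choose $a\geq0$ such that $aL+D$ is very ample. We omit $\pi^*$ from the notation. The restrictions of $\O(D')$ and $\O(D)$ to $D'$ agree. So for $0\leq j<bm$ the restriction of $\O(mL-jD')$ to $D'$ embeds in that of $\O((1+ab)mL)$. Therefore
\[ h^0(W',mL-bmD')\geq\frac{m^n\deg\pi}{n!}\Bigl(L^n-nb(1+ab)^{n-1}\epsilon\Bigr)-o(m^n), \]
and the bracket is positive for small $\epsilon$.
\end{proof}

Now let $Y\subset\P^r_{\F_p}$ be smooth, geometrically connected and quasi-projective. The height ${\rm ht}(y)$ of $y\in Y(K)$ is the degree of the corresponding map $\P^1\to\P^r$. A sequence of points is {\em generic} if every proper closed subset of $Y$ contains only finitely many of its terms.

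\begin{theo}\label{open}
Let $A$ be an abelian scheme over $Y$, and let $A_i$ be its fibres at a generic sequence of points $y_i\in Y(K)$. Suppose that $\g(A_i)\neq0$ and ${\rm ht}(y_i)=O(\cond(A_i))$. Then, for infinitely many $i$, the subalgebra $\g(A_i)$ contains a non-zero ideal of $\g(A)$.
\end{theo}

\begin{proof}
By Lemma \ref{untwist} and Zarhin's trick, we can assume that $A$ is untwisted and principally polarised. We work over $\F$, and pass to subsequences freely. Put $\g=\g(A)$ and $n_i=\cond(A_i)$. Let $\Pi\subset{\rm GL}(T_\ell A)$ be the geometric monodromy group, $\Pi(m)$ the kernel of reduction modulo $\ell^m$, and $\Pi_i\subset\Pi$ the geometric monodromy group of $A_i$, for some choice of path. We can assume that $H_m=\Pi_i\Pi(m)$ is independent of $i\geq m$. Put $H=\bigcap H_m$. Then for $i\geq m$ the point $y_i$ lifts to the finite \'etale cover $Y_m\to Y$ with fibre $\Pi/H_m$.

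\medskip
\noindent{\em Step 1: the theorem holds if ${\rm Lie}\,H$ contains a simple ideal $\n$ of $\g$.}
Write $\g=\n\oplus\n'$, and choose a corresponding open pro-$\ell$ subgroup $N\times N'\subset\Pi$ with $N\subset H$. Every element of $N$ is a limit of elements of the $\Pi_i$. As the Frattini subgroup of $N$ is open, $\Pi_i\cap(N\times N')$ surjects onto $N$ for large $i$. So $\g(A_i)$ surjects onto $\n$. Choose $\gamma\in N$ with $\Ad\,\gamma$ not unipotent, and $\gamma_i\in\Pi_i$ tending to $\gamma$. For large $i$, some eigenvalue of $\Ad\,\gamma_i$ occurs in $\n$, hence in $\g(A_i)$, but not in $\n'$. So $\g(A_i)\to\n'$ is not injective. Its kernel is an ideal of $\n$, and is therefore $\n$.

\medskip
From now on we assume that ${\rm Lie}\,H$ contains no non-zero ideal of $\g$, and derive a contradiction.

\medskip
\noindent{\em Step 2: if $\gamma\in\Pi$ and $\Ad\,\gamma\neq1$, the proportion of points of $\Pi/H_m$ fixed by $\gamma$ tends to $0$.}
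The limit is the Haar measure of the analytic set $\{x\in\Pi:x^{-1}\gamma x\in H\}$. If this is positive, the set has non-empty interior. After conjugating $\gamma$, we find an open subgroup $U$ such that $H$ contains all $U$-conjugates of $\gamma$. They topologically generate a subgroup of $H$ normalised by $U$. Its Lie algebra is an ideal, so it is finite. Then an open subgroup centralises $\gamma$, contrary to assumption.

\medskip
\noindent{\em Step 3: the ramification accumulates along a divisor.}
Let $\ov Y$ be the closure of $Y$. We shall construct the following data.
\begin{enumerate}
\item[(i)] A generically finite surjection $W\to\ov Y$ from a normal projective variety, a dense open $j\colon W^\circ\to W$ mapping to $Y$, and a connected effective Cartier divisor $D\subset W$.
\item[(ii)] For each closed point $w\in D$, an automorphism $\gamma_w$ of the monodromy $\Pi$-torsor over $U_w=W^\circ\times_W\Spec\,\O^{\rm h}_{W,w}$. Modulo each $\Pi(m)$, these form a section over $D$ of the direct image under $j$ of the sheaf of automorphisms. They thus define a single conjugacy class $\gamma$ in $\Pi$, and we require $\Ad\,\gamma\neq1$.
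\item[(iii)] Smooth projective curves $C'_i$, finite of bounded degree over $\P^1$, with maps $C'_i\to W$ lifting $y_i$, and finite sets $\Sigma_i\subset C'_i$ mapping to $D$, such that
\[ \sum_{x\in\Sigma_i}{\rm ord}_x(D)\geq\eta n_i \]
for a fixed $\eta>0$. If $x\in\Sigma_i$ maps to $w$, then on the punctured neighbourhood of $x$ the automorphism $\gamma_w$ is given by an element of the inertia group of $\P^1$ below $x$.
\end{enumerate}
It is enough to do this with $D$ a connected closed subscheme other than $W$, as we can then pass to the normalised blow-up. Note also that
\begin{equation}\label{deg}
\text{every line bundle on $W$ has degree $O(n_i)$ on $C'_i$,}
\end{equation}
since the pullback of $\O_{\ov Y}(1)$ is big and the sequence is generic.

Let $Y'\to Y$ be the Galois cover with group $\Delta=\Pi/\Pi(2)$. Let $\ov Y{}'$ be the normalisation of $\ov Y$ in $Y'$, and $C_i$ the normalisation of $\P^1$ in $y_i^*Y'$; this curve may be disconnected. Let $S_i\subset C_i$ be the set of points of bad reduction of $A_i$. For $\sigma\in\Delta\setminus\{1\}$ and $x\in C_i$, let $m_x(\sigma)$ be the multiplicity of $x$ in the fixed scheme of $\sigma$. If $V_\ell A_i$ is ramified below $x$, then either $x\in S_i$ or some $m_x(\sigma)$ is positive. Moreover, the image of wild inertia injects into $\Delta$, so the breaks are at most $\max_\sigma m_x(\sigma)$. Hence
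\[ n_i=O\Bigl(|S_i|+\sum_{\sigma\neq1}\sum_xm_x(\sigma)\Bigr), \]
and we can assume that one of the following two cases holds.

\smallskip
{\em First case: $n_i=O(|S_i|)$.} Choose an alteration $W\to\ov Y{}'$ with $W$ smooth and projective, and with $W\setminus W^\circ=\bigcup E_\nu$ a strict normal crossings divisor \cite{dJ96}. Choose covers $C'_i\to C_i$ of bounded degree mapping to $W$. By \eqref{deg}, the vector $({\rm ord}_xE_\nu)_\nu$ is bounded for at least half of the points $x$ above $S_i$. So there is a set $\Sigma_i$ of at least $\eta n_i$ such points at which this vector has a fixed value $(a_\nu)$, and which map to a fixed connected component $D$ of $\bigcap_{a_\nu>0}E_\nu$.

The monodromy on $W^\circ$ is pro-$\ell$. By Abhyankar's lemma, a generator of $\Z_\ell(1)$ defines a local monodromy operator $\gamma_\nu$ at every point of $E_\nu$, central in the local monodromy group. Put $\gamma_w=\prod\gamma_\nu^{a_\nu}$. At $x\in\Sigma_i$ this generates the image of the inertia group of $C'_i$. It is therefore unipotent and non-trivial, so $\Ad\,\gamma\neq1$.

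\smallskip
{\em Second case: $|S_i|=o(n_i)$, and $n_i=O(\sum_xm_x(\sigma))$ for a fixed $\sigma\neq1$.} Let $\phi\colon Y'\to{\cal A}$ be the classifying map to the moduli space of principally polarised abelian varieties with level $\ell^2$ structure, and let ${\cal T}$ be the universal Tate module. Choose a smooth projective compactification $P$ of ${\cal A}$ with strict normal crossings boundary $\bigcup E_\nu$ \cite[Chs.~IV, V]{FC90}. Let $\widetilde P$ be the blow-up of $P\times P$ in the product of the ideals of the $E_\nu\times E_\nu$. The diagonal lifts to a closed immersion $\delta\colon P\to\widetilde P$. If $z_1,z_2,\ldots$ are local coordinates on $P$ with boundary $z_1\cdots z_e=0$, then $\delta(P)$ is locally defined by
\[ z'_\nu/z_\nu-1\quad(\nu\leq e),\qquad z'_\nu-z_\nu\quad(\nu>e). \]
These functions and the $z_\nu$ are coordinates on $\widetilde P$, and the boundary of $\widetilde P$ is again $z_1\cdots z_e=0$. So $\delta$ induces isomorphisms on local tame fundamental groups. Hence the identity of ${\cal T}$ extends uniquely to an isomorphism ${\rm pr}_1^*{\cal T}\cong{\rm pr}_2^*{\cal T}$ over the complement of the boundary in the henselisation of $\widetilde P$ at any point of $\delta(P)$. By uniqueness, these isomorphisms form a section along $\delta(P)$.

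Let $W$ be the normalisation of the closure of $W^\circ=Y'$ in $\ov Y{}'\times\widetilde P$, where $Y'$ maps to $\widetilde P$ by $(\phi,\phi\sigma)$. Let $D_0$ be the scheme-theoretic inverse image of $(\ov Y{}')^\sigma\times\delta(P)$. It is disjoint from $Y'$. For $w\in D_0$, the above isomorphism gives $\phi^*{\cal T}\cong\sigma^*\phi^*{\cal T}$ on $U_w$. As $\phi^*{\cal T}$ is the pullback of $T_\ell A$ from $Y$, this is an automorphism $\gamma_w$ of $T_\ell A|_{U_w}$.

Take $C'_i=C_i$. Let $x$ be fixed by $\sigma$, with local parameter $s$. For non-zero $z\in\F[[s]]$, the series $\sigma z-z$ vanishes to order at least $m_x(\sigma)$, and $\sigma z/z-1$ to order at least $m_x(\sigma)-1$. So ${\rm ord}_x(D_0)$ is at least $m_x(\sigma)$ if $x\notin S_i$, and at least $m_x(\sigma)-1$ if $x\in S_i$. Discard the points of $S_i$ with $m_x(\sigma)=1$. Since $|S_i|=o(n_i)$, the inequality in (iii) holds for the set $\Sigma_i$ of remaining fixed points mapping to a suitable connected component $D$ of $D_0$.

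Let $x\in\Sigma_i$. If $x\notin S_i$, then $T_\ell A$ is constant over $\F((s))$, and $\gamma_w$ is the action of $\sigma^{\pm1}$ on it. If $x\in S_i$, then $T_\ell A$ is constant over $\F((s))(s^{1/\ell^\infty})$. As $\sigma s/s$ is a $1$-unit, $\sigma$ has a unique extension $\tilde\sigma$ to this field which multiplies each $s^{1/\ell^n}$ by a $1$-unit. It then multiplies each $z_\nu^{1/\ell^n}$, for $\nu\leq e$, by the $\ell^n$th root of $z'_\nu/z_\nu$ that is a $1$-unit. This is exactly the identification of Kummer covers used to define $\gamma_w$, so $\gamma_w$ is the action of $\tilde\sigma^{\pm1}$. In both cases $\gamma_w$ is given by an inertia element with non-trivial image in $\Delta$. As $D$ is connected, $\gamma_w$ lies in $\Pi$ for all $w\in D$. As $A$ is untwisted, $\Ad\,\gamma\neq1$. This completes the construction.

\medskip
\noindent{\em Step 4: the contradiction.}
Let $\pi\colon W_m\to W$ be the normalisation of $W$ in $W^\circ\times_YY_m$. The points of $W_m$ over $w\in D$ correspond to the connected components of $U_w\times_YY_m$. Let $D_m\subset\pi^*D$ consist of the points whose component is fixed pointwise by $\gamma_w$. By (ii), it is open and closed in $\pi^*D$. Its degree over $D$ is the number of fixed points of $\gamma$ on $\Pi/H_m$. On the other hand, the image of $\pi_1(W^\circ)$ is open in $\Pi$, so every component of $W_m$ has degree at least $\eta'[\Pi:H_m]$, for a fixed $\eta'>0$.

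Fix a very ample $L$ on $W$, and let $b\geq1$. By Step 2 and Lemma \ref{big}, there is an $m$ such that $\pi^*L-bD_m$ is big on every component of $W_m$. For $i\geq m$, the lift of $y_i$ to $Y_m$ gives a map $C'_i\to W_m$. This lift is fixed by the inertia groups of $\P^1$, so $\Sigma_i$ maps to $D_m$ by (iii). As the sequence is generic, for large $i$ we get
\[ \deg(L|_{C'_i})\geq b\deg(D_m|_{C'_i})\geq b\eta n_i. \]
For large $b$ this contradicts \eqref{deg}.
\end{proof}

\section{The Kuga--Satake construction}

We need the following form of the Kuga--Satake construction.

\begin{theo}\label{KS}
Let $X/k$ be a K3 surface of finite height. After a separable extension of $k$ of degree bounded in terms of $p$, there are a polarisation $\xi$ of $X$ and an abelian variety $A/k$ of dimension $2^{27}$ with the following properties.
\begin{enumerate}
\item[{\rm(1)}] For every $\lambda$ we have $V_\lambda A\neq0$, and there is a $\Ga$-equivariant linear map from $\xi^\perp\subset\Lambda_\lambda\otimes\Q$ to $\End(V_\lambda A)$ under which $v^2=\kappa(v,v)$. Here $\kappa$ is a fixed non-zero integer.
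\item[{\rm(2)}] An element of the Zariski closure of the image of $\Ga$ in ${\rm GL}(V_\ell A)$ which commutes with $\xi^\perp$ is a scalar.
\end{enumerate}
\end{theo}

\begin{proof}
This is the construction of \cite[\S\S4--5]{MP15}, \cite[Appendix A]{KMP16} and \cite[\S\S4--6]{IIK21}. For the map at $p$ see also \cite[\S3]{LS24}. We only comment on the points not stated there.

A primitive polarisation exists once $\Ga$ acts trivially on $\NS(\ov X)$. The construction maps a double cover of the smooth locus of the moduli stack to the integral model of the orthogonal Shimura variety of an auxiliary lattice, self-dual at $p$, which contains the primitive K3 lattice. As in \cite{OS18}, we can use ${\rm E}_8^{\oplus3}\oplus{\rm U}^{\oplus2}$ for every degree. The Kuga--Satake abelian scheme lives on a finite \'etale cover of this one stack, which bounds the degree of the extension. The Galois action factors through the spinor similitude group, and fixes the orthogonal complement of the primitive lattice; this gives (2).

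Finally, the part of slope $-1/h$ of $\H^2_{\rm cris}(\ov X)(1)\otimes\Q$ is isotropic of dimension $h$. The product of a basis in the Clifford algebra spans a line of slope $-1$ in $\End(\H^1_{\rm cris}(\ov A))\otimes\Q$. So the slopes $0$ and $1$ occur for $A$, and $V_pA\neq0$.
\end{proof}

For the rest of this section, suppose that $k$ is a global field and $A$ has level $\ell^2$. Let $H$ be the Zariski closure of the image of $\Ga$ on $V_\ell A\otimes\ov\Q_\ell$. It is a connected reductive group. Let $\cV$ be the orthogonal complement of $\NS(\ov X)$ in $\Lambda_\ell\otimes\ov\Q_\ell$. By the Tate conjecture for K3 surfaces \cite{MP15,KMP16,IIK21}, we have $\cV^H=0$. We shall use three known facts.

\begin{itemize}
\item There are infinitely many places $x$ whose Frobenius generates a Zariski dense subgroup of a maximal torus $\T\subset H$ (Serre; see \cite[\S5]{Chi04}). Evaluation at Frobenius identifies the characters of $\T$ with a group of algebraic numbers, stable under ${\rm Gal}(\ov\Q/\Q)$.
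\item For a K3 surface over a finite field, the Frobenius eigenvalues on $\H^2(1)$ that are not roots of unity are conjugate over $\Q$ \cite[Theorem 1]{Tae16}. So {\em the non-zero weights of $\T$ in $\cV$ form a single Galois orbit}.
\item Let $U$ be a direct summand of a tensor construction on the $\ov\Q_\ell$-Tate module of an abelian scheme over a smooth $\F_p$-variety. For $\tau\in{\rm Aut}(\ov\Q_\ell)$ there is a semisimple lisse sheaf $U^\tau$ whose Frobenius eigenvalues are obtained by applying $\tau$ to those of $U$ \cite{Dri12}. By Chebotarev's theorem, it is a summand of the same tensor construction, and is irreducible if $U$ is.
\end{itemize}

\begin{prop}\label{dichotomy}
Let $\cB$ be an abelian scheme with level $\ell^2$ and constant Newton polygon over a smooth connected $\F_p$-variety $Z$, and let $B$ be its fibre at a point of $Z(k)$. Suppose that $B$ has the same factors as $A$, and that $\g(B)$ contains a non-zero ideal of $\g(\cB)$. Let $E$ be the intersection of the centres of $\End(\cB)\otimes\Q$ and $\End(B)\otimes\Q$; it acts on $A$ up to isogeny. Then one of the following holds.
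\begin{enumerate}
\item[{\rm(I)}] $\End(\cB)\otimes\Q=\End(B)\otimes\Q$.
\item[{\rm(II)}] For every $\lambda$, there is no non-zero $\Ga$-equivariant map from $\NS_\lambda^\perp\otimes\Q$ to $\End_E(V_\lambda A)$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $V=V_\ell B\otimes\ov\Q_\ell$, and let $G\subset{\rm GL}(V)$ be the Zariski closure of the image of $\pi_1(Z)$. It is connected and reductive, and we can regard $H$ as a subgroup of $G$. Let $N$ be the largest normal subgroup of $G$ contained in $H$. By hypothesis, its Lie algebra $\n$ is not abelian. Write ${\rm Lie}\,H=\n\oplus\n'$, where $\n'$ is the ideal orthogonal to $\n$ under the trace form of $V$.

Choose $x$ as above, mapping into $Z$, such that $X$ and $A$ have good reduction at $x$ with no jump in the Newton polygon. The trace form induces a Galois-invariant inner product on the space $\Phi$ of rational characters of $\T$. Let $\Phi_0\subset\Phi$ be the subspace of characters trivial on $\n\cap{\rm Lie}\,\T$. We claim that it is Galois-stable. As $G/H$ is affine, $N$ is the common kernel of the irreducible representations $U$ of $G$ with $U^H\neq0$. So their weights span $\Phi_0$. Such a $U$ is pure of weight $0$, and $\dim U^H$ is the order of the pole at $s=1$ of its $L$-function over $k$. Hence $(U^\tau)^H\neq0$ for all $\tau$, which proves the claim.

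Let $S$ be the intersection of $H$ with the centre of $G$.

\smallskip
Suppose first that $S$ acts trivially on some irreducible constituent $U$ of $\cV$. Write $U=U_1\otimes U_2$ as a representation of $\n\oplus\n'$. The centre of $N^\circ$ is central in $G$, so it acts trivially on $U$. Hence $U_1$ has a zero weight. If $U_2$ were non-trivial, $U$ would have a non-zero weight in $\Phi_0$. By Galois conjugation, all weights of $\cV$ would lie in $\Phi_0$, so $\n$ would act trivially on $\cV$. This contradicts Theorem \ref{KS}(2). So $U_2$ is trivial, and $U$ has a non-zero weight in $\Phi_0^\perp$. The same argument now shows that $\n'$ consists of scalars. But scalars in $H$ lie in $N$. Hence $\n'=0$, and $H=N$ is normal in $G$.

It follows that ${\cal E}=\End_H(V)$ is a direct summand of the lisse sheaf $\End(V)$ on $Z$. Fix a $p$-adic valuation on the algebraic numbers in $\ov\Q_\ell$. On any smooth curve mapping to $Z$, the Newton polygons of ${\cal E}$ and of its complement are semicontinuous, because these sheaves have crystalline companions \cite{Abe18,Kat79}. The Newton polygon of their direct sum is constant, so both are constant on $Z$. At the image of $x$, all slopes of ${\cal E}$ are zero. So the Frobenius eigenvalues of ${\cal E}$, at all closed points, are units at every place above $p$. Being quotients of Weil numbers of the same weight, they are roots of unity. Being congruent to $1$ modulo $\ell^2$, they are equal to $1$. Thus $G$ acts trivially on ${\cal E}$. This says that $\End_G(V)=\End_H(V)$, which is (I).

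\smallskip
Suppose now that $S$ acts by a non-trivial character on every constituent of $\cV$. As $S$ is central in both $G$ and $H$, it lies in $\T$ and in $E\otimes\ov\Q_\ell$. So $\cV$ and $\End_E(V_\ell A)$ have no weight in common, that is, no common eigenvalue of Frobenius at $x$. We transfer this to an arbitrary $\lambda$. Let $\pi$ be the Frobenius endomorphism of the reduction $A_x$. The eigenvalues on $\End_E(V_\lambda A)$ are among the numbers $\alpha(\pi)/\beta(\pi)$, where $\alpha,\beta\colon E[\pi]\to\ov\Q$ are homomorphisms that agree on $E$. For $\lambda=\ell$ all these numbers occur. The eigenvalues on $\NS_\lambda^\perp$ are among those on $\cV$; for $\lambda=p$ this follows from \cite{KM74}. Hence (II) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Specialising as in Lemma \ref{global}, so as to preserve the image of $\Ga$ on $\Lambda_p\oplus\Lambda_\ell$, we can assume that $k$ is global. The Picard number is preserved, by the Tate conjecture. After enlarging $k$, we are in the above setting.

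Let $\cM$ be the crystalline analogue of $\cV$, with coefficients in $\ov\Q_p$. It is a direct summand of the endomorphisms of the Dieudonn\'e isocrystal of $A$, so it is overconvergent and semisimple \cite{Pal22}. The identity component of its monodromy group, with its representation, is the same as for $\cV$ \cite[Theorem 1.2.1]{DA20}. Let ${\mathfrak m}$ be its Lie algebra. A cocharacter splitting the slope filtration gives gradings $\cM=\cM_{-1}\oplus\cM_0\oplus\cM_1$ and ${\mathfrak m}=\bigoplus{\mathfrak m}_j$, where the $\cM_{\pm1}$ are isotropic of dimension $h$. By D'Addezio's parabolicity theorem \cite{DA23}, the monodromy group of the underlying convergent $F$-isocrystal is the stabiliser of the slope filtration. So the Zariski closure of $\Ga$ acting on $(\Lambda_p/\NS_p)\otimes\ov\Q_p\cong\cM_0$ has as Lie algebra the image of ${\mathfrak m}_0$. By \eqref{br}, $X$ is exceptional if and only if ${\mathfrak m}_0$ kills a non-zero $v\in\cM_0$.

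In case (2), ${\mathfrak m}_0$ acts through ${\mathfrak{so}}(\cM_0)$. This kills a non-zero vector exactly when $\dim\cM_0=22-\rho-2h$ equals $1$.

In case (1), suppose that $v$ exists. Let $e_\pm$ span $\cM_{\pm1}$, and write ${\mathfrak m}_{\pm1}=e_\pm\wedge Q_\pm$ with $Q_\pm\subset\cM_0$. These subspaces have the same dimension, as ${\mathfrak m}$ is reductive. Since ${\mathfrak m}$ does not kill $v$, we can assume that $(a,v)\neq0$ for some $a\in Q_+$. For $b\in Q_-$, the element $[e_+\wedge a,e_-\wedge b]$ of ${\mathfrak m}_0$ kills $v$, which says that $(a,v)b=(b,v)a$. So $Q_-=Q_+$ is spanned by $a$. Also $(a,a)\neq0$, as otherwise $[{\mathfrak m}_1,{\mathfrak m}_{-1}]=0$. Hence $e_-,a,e_+$ span an irreducible constituent of dimension $3$.

Now the non-zero weights of $\cV$ are conjugate, and have multiplicity one because $X$ is ordinary at $x$. So if $U$ is one constituent of $\cV$, every other is of the form $U^\tau$. All constituents therefore have dimension $3$, and $3$ divides $22-\rho$.
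\end{proof}

\section{Completion of the proof}

Let $\O$ be an order in a semisimple algebra over $\Q$ or $\Q_\lambda$, and $\O^\vee$ its dual lattice for the reduced trace. Call $\O$ {\em $c$-separable} if $c\O^\vee\subset\O$. This property passes to completions, to images in direct factors of the algebra, to larger orders, and to the rings $e\O e$ for idempotents $e\in\O$. We need three lemmas.

\begin{lem}\label{clifford}
Let $X$ and $A$ be as in Theorem \ref{KS}, with $k$ global and $A$ semistable. Let $R$ be the $\Z_\lambda$-span of the image of $\Ga$ in $\End(V_\lambda A)$, and define $\Lambda^0$ and $\Lambda^1$ using $\Ga'=\Ga$. Let $\O$ be a $c$-separable order in a semisimple unital subalgebra of $R\otimes\Q$, with $c\O\subset R$. Suppose that either
\begin{enumerate}
\item[{\rm(I)}] $\O\otimes\Q=R\otimes\Q$; or
\item[{\rm(II)}] $\O$ is central in $R\otimes\Q$, and there is no non-zero $\Ga$-equivariant map $\Lambda^1\otimes\Q\to\End_\O(V_\lambda A)$.
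\end{enumerate}
Then {\rm(a)} and {\rm(b)} of Theorem \ref{lattice} hold with a constant depending only on $c$.
\end{lem}

\begin{proof}
Put $V=V_\lambda A\oplus V_\lambda A$. Let $v\in\xi^\perp$ and $\xi$ act on $V$ by
\[ \begin{pmatrix}v&0\\0&-v\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}0&\kappa(\xi,\xi)\\1&0\end{pmatrix}. \]
This gives an equivariant embedding $\Lambda\otimes\Q\subset\End(V)$ with $vw+wv=2\kappa(v,w)$. By Corollary \ref{tate}, $\Lambda\otimes\Q$ is semisimple. So it is the direct sum of $\Lambda^0\otimes\Q$ and $\Lambda^1\otimes\Q$, and the latter has no trivial quotient. In both cases, therefore, every equivariant map $\Lambda^1\otimes\Q\to\End_\O(V)$ is zero.

The $\Z_\lambda$-algebra generated by $\Lambda$ is a finitely generated module, normalised by $\Ga$. So there is a lattice $T\subset V$ stable under both $\Ga$ and $\Lambda$. As $\Lambda$ is unimodular, the Clifford relation gives
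\begin{equation}\label{sat}
2\kappa\bigl((\Lambda\otimes\Q)\cap\End(T)\bigr)\subset\Lambda.
\end{equation}

Let $(a_j)$ be a basis of $\O$, and $(a_j^*)$ the dual basis for the trace of the regular representation. Then $\sum a_ja_j^*=1$, and $\epsilon(u)=\sum a_jua_j^*$ is a projection of $\End(V)$ onto $\End_\O(V)$. It is independent of the basis, so it is $\Ga$-equivariant. Hence it kills $\Lambda^1$, while it is the identity on $\Lambda^0$. Since $\dim V$ is bounded, there is an integer $c_1\geq1$, depending only on $c$, such that $c_1\sum a_j\otimes a_j^*\in R\otimes R$.

For $v\in\Lambda$, the element $c_1\epsilon(v)$ preserves $T$. By \eqref{sat}, $2\kappa c_1\epsilon(v)\in\Lambda^0$, which gives (a). Now let $v\in\Lambda^1\otimes\Q$ be $\Ga$-invariant modulo $\Lambda^1$. Then $uv-vu\in\End(T)$ for all $u\in R$, so
\[ c_1v\equiv c_1\epsilon(v)=0\quad\bmod\End(T). \]
By \eqref{sat}, $2\kappa c_1v\in\Lambda^1$, which gives (b).
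\end{proof}

\begin{lem}\label{index}
Let $G\subset1+p^2{\rm M}_n(\Z_p)$ be a group, and $G'$ a subgroup of index at most $e$. Let $R$ and $R'$ be their $\Z_p$-spans. Then $cR\subset R'$ for some $c\geq1$ depending only on $p$, $n$ and $e$.
\end{lem}

\begin{proof}
Let $\gamma\in G$, and put $y=\gamma^{e!}-1\in R'$ and $w=2+v_p(e!)$. The matrix $y/p^w$ is integral, so $y^j\in p^{(j-n)w}R'$ for all $j\geq0$, by the Cayley--Hamilton theorem. In the series $\gamma=\sum_j\binom{1/e!}{j}y^j$, the $j$th coefficient has valuation at least $-j(w-1)$. Hence $p^{nw}\gamma\in R'$.
\end{proof}

\begin{lem}\label{family}
Let $M_i$ be separable extensions of $K$ of bounded degree, and $B_i/M_i$ principally polarised abelian varieties of bounded dimension with level $\ell^2$. Suppose that the genus of $M_i$ and $h(B_i)$ are $O(n_i)$, where $n_i\geq1$. After passing to a subsequence, there are a smooth geometrically connected quasi-projective $\F_p$-variety $Y$, a connected finite \'etale cover $Z\to Y$, an abelian scheme $\cB/Z$ with level $\ell^2$ and constant Newton polygon, and a generic sequence $y_i\in Y(K)$ with ${\rm ht}(y_i)=O(n_i)$, such that the fibre of $(Z,\cB)$ at $y_i$ is $(\Spec\,M_i,B_i)$.
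\end{lem}

\begin{proof}
We can assume that $e=[M_i:K]$ and $\dim B_i$ are constant. By Riemann--Roch, $M_i$ is generated over $K$ by a function $u_i$ of degree $O(n_i)$. Let ${\cal A}$ be the moduli space with level $\ell^2$ structure over $\F_p$. The Hodge line bundle is ample on its minimal compactification \cite[V.2]{FC90}, so $(B_i,u_i)$ is a point of $({\cal A}\times{\mathbb A}^1)(M_i)$ of height $O(n_i)$. Its conjugates define a $K$-point $y_i$ of height $O(n_i)$ of ${\rm Sym}^e({\cal A}\times{\mathbb A}^1)$. It lies in the open subset where the $e$ points are distinct. This open subset carries a tautological \'etale cover of degree $e$, which maps to ${\cal A}$.

By noetherian induction, a subsequence is generic in some integral closed subvariety. Let $Y$ be a small enough smooth open subset of this subvariety. Then $Y$ is geometrically connected because it has a $K$-point, and $Z$ is connected because it has a connected fibre.
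\end{proof}

\begin{proof}[Proof of Theorem \ref{lattice}]
By Lemma \ref{global}, it is enough to show that for any sequence of triples $(k_i,X_i,\lambda_i)$, with $k_i/K$ separable of bounded degree, a single constant works along a subsequence. We can assume that $\lambda_i\neq\ell$ for a fixed prime $\ell\neq p$, and that either all $\lambda_i$ or none of them are equal to $p$. We are free to replace the $k_i$ by separable extensions of bounded degree. So let $A_i/k_i$ be as in Theorem \ref{KS}, with level $\ell^2$.

Suppose first that $\g(A_i)=0$ for all $i$. Then the geometric monodromy is trivial, so $A_i$ is isogenous to an abelian variety over the constant field of $k_i$. This field has bounded size, so the Frobenius endomorphism $\pi_i$ has one of finitely many minimal polynomials. The span of the Galois group in $\End(V_{\lambda_i}A_i)$ is the image of $\Z[\pi_i]\otimes\Z_{\lambda_i}$, and Lemma \ref{clifford}(I) applies.

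We can thus assume that $\g(A_i)\neq0$. Put $n_i=\cond(\Res_{k_i/K}A_i)\geq1$.

\medskip
\noindent{\em Step 1: a field of small genus.}
Let $A'_i/K$ be given by Lemma \ref{untwist} applied to $\Res_{k_i/K}A_i$, and put $L_i=K(A'_i[\ell^2])$. At every place, a ramification subgroup acting trivially on $\g(A'_i)$ acts trivially on $V_\ell A'_i$, and hence on $L_i$. So the number of geometric bad places of $A'_i$, and the degree of the discriminant of $L_i/K$, are $O(n_i)$. Over $L_i$, choose an abelian subvariety $A''_i$ of $A'_i$ with the same factors as $A_i$. It has level $\ell^2$, and $\chi(A''_i)=O(n_i)$. Replace $k_i$ by $k_iL_i$.

We define a separable extension $M_i/L_i$ of bounded degree and of genus $O(n_i)$. If $\lambda_i\neq p$, take $M_i=k_i\cap L_i(A''_i[\lambda_i^\infty])$. It is tame over $L_i$ and ramified only at bad places of $A''_i$, which gives the bound on the genus.

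If $\lambda_i=p$, take the field cut out by $T_pA''_i/p^2$, and replace $k_i$ by $k_iM_i$. To bound the genus, apply Theorem \ref{szpiro} and Zarhin's trick to $A''_i$, and then Lemma \ref{family}. The \'etale part of the $p^2$-torsion of the resulting abelian scheme is trivialised by a finite \'etale cover of $Y$. On a dense open subset, this cover is given by a single polynomial. Specialising it at $y_i$, we see that $M_i$ embeds in the function field of a curve of bidegree $(O(1),O(n_i))$ in $\P^1\times\P^1$.

Let $R_i$ be the $\Z_{\lambda_i}$-span of the Galois group of $M_i$ in $\End(V_{\lambda_i}A''_i)$, and $R'_i\subset R_i$ that of the Galois group of $k_i$. Then
\begin{equation}\label{RR}
c_0R_i\subset R'_i
\end{equation}
for a fixed $c_0\geq1$. Indeed, the two rings are equal if $\lambda_i\neq p$, and Lemma \ref{index} applies otherwise. Since $A_i$ and $A''_i$ have the same factors, $R'_i$ is also the span of the Galois group of $k_i$ in $\End(V_{\lambda_i}A_i)$.

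\medskip
\noindent{\em Step 2: realising $R_i$ in a Tate module.}
By Corollary \ref{tate}, the Galois module $R_i\otimes\Q$ is a direct summand of a bounded multiple of $V_{\lambda_i}A''_i$. So $R_i$ is a direct summand of the $\lambda_i$-adic Tate module of an abelian variety over $M_i$ related to a bounded power of $A''_i$ by an isogeny of $\lambda_i$-power degree. Apply Theorem \ref{szpiro} to this abelian variety, and then Zarhin's trick. We obtain a principally polarised $B_i/M_i$ of bounded dimension, with level $\ell^2$ and the same factors as $A_i$, such that
\[ h(B_i)=O(n_i),\qquad R_i\text{ is a direct summand of }T_{\lambda_i}B_i. \]

\medskip
\noindent{\em Step 3: endomorphisms.}
Let $Y$, $Z$, $\cB$ and $y_i$ be given by Lemma \ref{family} for these $B_i$. The fibre of $\Res_{Z/Y}\cB$ at $y_i$ is $\Res_{M_i/K}B_i$. It has the same factors as $\Res_{k_i/K}A_i$, so its invariant $\cond$ is $n_i$. Thus Theorem \ref{open} applies. The ideal it provides has non-zero projection to some sheet of $Z\to Y$. So, along a subsequence, $\g(B_i)$ contains a non-zero ideal of $\g(\cB)$, and we can apply Proposition \ref{dichotomy} over $k_i$.

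In case (I), the order $\End(B_i)$ contains the fixed order $\End(\cB)$ with finite index. So it is $c$-separable for a fixed $c$. By Corollary \ref{tate}, so is the ring of Galois-equivariant endomorphisms of $T_{\lambda_i}B_i$ over $M_i$. Hence so is the ring $R_i^{\rm op}$ of endomorphisms of its direct summand $R_i$. In view of \eqref{RR}, Lemma \ref{clifford}(I) applies with $\O=R_i$.

In case (II), the algebra $E$ is one of the finitely many subalgebras of the centre of $\End(\cB)\otimes\Q$. So the image $\O$ of $(E\cap\End(\cB))\otimes\Z_{\lambda_i}$ in $\End(T_{\lambda_i}B_i)$ is $c$-separable for a fixed $c$. As $E$ is central in $\End(B_i)\otimes\Q$, Corollary \ref{tate} shows that $\O$ lies in the centre of $R_i\otimes\Q$. It preserves the direct summand $R_i$ of $T_{\lambda_i}B_i$, so $\O\subset R_i$. Finally, the Galois group of $k_i$ acts trivially on $\NS(\ov X_i)$, since its $\ell$-adic image has connected Zariski closure. So $\Lambda^1\subset\NS_{\lambda_i}^\perp$, and by \eqref{RR} Lemma \ref{clifford}(II) applies.

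In both cases (a) and (b) hold over $k_i$ with a constant independent of $i$.
\end{proof}

\end{document}
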